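\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{An Edrei--Thoma theorem for block Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the totally non-negative doubly infinite block Toeplitz matrices, for blocks of any size and shape. They are exactly the limits of transition matrices of periodically weighted non-intersecting paths. For symbols with non-zero determinant we prove a product formula that extends the Edrei--Thoma formula: the zeros become periodic Bernoulli steps, the poles become periodic geometric steps, and the exponential becomes a multiplicative integral. We also parametrize the regular symbols, which were left undescribed in the work of Lam and Pylyavskyy. For $p\times p$ blocks they are in explicit bijection with a class of $(p-1)$-tuples of discrete measures on alternating half-lines.
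\end{abstract}

\section{Introduction}

A matrix is totally non-negative if all its minors are non-negative. The Toeplitz matrices with this property were determined by Aissen, Schoenberg and Whitney \cite{ASW} and Edrei \cite{E1,E2}, and again by Thoma \cite{Th}. Apart from matrices of rank one, their symbols are the functions
\begin{equation}\label{eq:edrei}
c\,z^k e^{\gamma^+z+\gamma^-/z}\prod_{n\ge1}\frac{(1+\beta_n^+z)(1+\beta_n^-/z)}{(1-\alpha_n^+z)(1-\alpha_n^-/z)},
\end{equation}
with $k\in\Z$ and non-negative summable parameters. This formula describes the characters of the infinite symmetric and unitary groups, and it lists the steps from which Schur processes are built. In this paper we solve the same problem for block Toeplitz matrices.

The question comes up in the study of periodically weighted tilings. Berggren and Duits \cite{BD} considered point processes whose weights are products of minors of block Toeplitz matrices. Their formulas are the starting point for the analysis of the doubly periodic Aztec diamond in \cite{BB}; see \cite{BBG} for recent developments. Total non-negativity is what makes these weights probabilities. The symbols used in \cite{BD} are finite products of periodic Bernoulli and geometric steps, and one would like to know which other symbols there are.

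The closest earlier work is that of Lam and Pylyavskyy \cite{LP1,LP2}, who call these two kinds of steps whirls and curls. They described the totally non-negative part of the polynomial loop group. They also showed that a triangular symbol is a product of curls, whirls, Chevalley generators and a remainder, which they call regular, from which none of these can be split off. The remainder corresponds to the exponential in \eqref{eq:edrei}, whose identification is the deep part of the scalar theorem. To our knowledge it has not been identified for general block size. Two small cases are understood. For $2\times2$ blocks the remainder can be treated by Krein's theory of strings \cite{KK}. For $2\times1$ blocks, that is, for Hurwitz matrices, the classification is due to Dyachenko \cite{D1,D2}. Other rectangular blocks appear in \cite{GS,AW}.

In Section \ref{sec:prelim} we fix notation and state the results from the literature that we use. Section \ref{sec:main} contains our three theorems. Theorem \ref{thm:closure} characterizes all totally non-negative block Toeplitz matrices, with no assumption on the shape of the blocks, the rank of the symbol or its convergence. Theorem \ref{thm:product} is the matrix version of \eqref{eq:edrei}. Theorem \ref{thm:regular} parametrizes the regular symbols. In contrast to the scalar case, they form an infinite-dimensional family.

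Regular symbols are treated in Section \ref{sec:regular}. We show that their leading principal minors have zeros on alternating half-lines, and that the triangular factors in their Gauss decomposition are iterated Cauchy transforms of the type introduced by Nikishin \cite{Ni}. This structure is familiar from the discrete cubic string \cite{LS,BGS}, and poles and residues are standard coordinates on spaces of rational curves in flag varieties \cite{FKMM}. The point here is that total non-negativity forces the structure, and survives a suitable truncation of the spectrum. In Section \ref{sec:fact} we deduce the product formula. Singular and rectangular symbols need a different idea. In Section \ref{sec:singular} we show that splitting off a Bernoulli step is a convex problem, so that non-periodic approximate solutions can be averaged to a periodic one. We end with examples in Section \ref{sec:examples}.

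\section{Totally non-negative block Toeplitz matrices}\label{sec:prelim}

\subsection{Matrices and symbols}

A real matrix $T=(T(i,j))_{i,j\in\Z}$ is \emph{$p\times q$ block Toeplitz} if $T(i+p,j+q)=T(i,j)$. Its symbol is the $p\times q$ matrix of formal series
$$\phi_{rs}(z)=\sum_{k\in\Z}T(r,s+qk)z^k,\qquad 1\le r\le p,\quad 1\le s\le q .$$
We abbreviate totally non-negative by TN, and write $T(I,J)$ for submatrices. We often use one letter for a matrix and its symbol. Then $X(i,j)$ is an entry of the infinite matrix and $X_{rs}(z)$ is an entry of the symbol.

Products of matrices correspond to products of symbols, and convergent products of TN matrices are TN by the Cauchy--Binet formula. Total non-negativity is also preserved by the rescaling $z\mapsto\rho z$ with $\rho>0$, by transposition, which replaces $\phi(z)$ by $\phi(1/z)^T$, and by the \emph{reflection} $T(i,j)\mapsto T(-j,-i)$. The reflection preserves upper triangularity and reverses products.

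\begin{lemma}\label{lem:annulus}
A TN block Toeplitz matrix either has rank at most one, or has a symbol that converges in an annulus.
\end{lemma}
\begin{proof}
Delete all zero rows and columns. The $2\times2$ minors show that if $T(i,j)=0$, then $T$ vanishes on one of the quadrants $\{i'\le i,\ j'\ge j\}$ and $\{i'\ge i,\ j'\le j\}$. In the first case put $R=\infty$, and in the second put $r=0$. Where it is defined, the ratio $T(i,j)/T(i,j-q)=T(i,j)/T(i+p,j)$ is non-increasing in $j$ and non-decreasing in $i$. If $R$, respectively $r$, is not yet defined, let $1/R$, respectively $1/r$, be the limit of this ratio as $j\to+\infty$, respectively $j\to-\infty$. By periodicity the limits do not depend on $i$, and the symbol converges for $r<|z|<R$. If $r=R$, then all entries are positive and the ratio is constant. It is a product of the non-increasing functions $T(i',j)/T(i'+1,j)$ of $j$. These are then constant, and $T$ has rank one.
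\end{proof}

\subsection{The basic symbols}

For $\ba=(a_1,\dots,a_p)\in[0,\infty)^p$, extended periodically, put $|\ba|=a_1+\dots+a_p$. Let $A(\ba)$ be the matrix with entries $a_i$ at the positions $(i,i+1)$ and zeros elsewhere. Its symbol is
$$A(z;\ba)=\begin{pmatrix}0&a_1&&\\&\ddots&\ddots&\\&&0&a_{p-1}\\a_pz&&&0\end{pmatrix}.$$
The \emph{shift} is $S=A(1,\dots,1)$. The \emph{Bernoulli step} (whirl) and the \emph{geometric step} (curl) are
$$M(\ba)=I+A(\ba),\qquad N(\ba)=(I-A(\ba))^{-1}.$$
Both are TN, and the symbol of $N(\ba)$ converges for $|z|<1/(a_1\cdots a_p)$. For $p\ge2$, the \emph{Chevalley generator} $e_i(a)$ is the Bernoulli step with $a_i=a$ and all other parameters zero. A \emph{Poisson step} is the value $E=E_1$ of the solution of
\begin{equation}\label{eq:poisson}
\partial_tE_t=E_t\,A(\ba(t)),\qquad E_0=I,
\end{equation}
where $\ba:[0,1]\to[0,\infty)^p$ is bounded and measurable. For $p=1$ it is $e^{\gamma z}$.

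We call the following symbols, of any size, \emph{elementary}: Bernoulli and geometric steps, shifts, constant non-negative diagonal matrices, identity matrices with some columns deleted, and the symbols of the transposes of all of these. A finite product of elementary symbols is the path matrix of a weighted network on a cylinder.

Let $\cU$ be the semigroup of upper unitriangular TN $p\times p$ block Toeplitz matrices. The size $|X|=\sum_{i=1}^pX(i,i+1)$ is additive on $\cU$, and each factor of a product is entrywise at most the product. A $2\times2$ minor gives
\begin{equation}\label{eq:submult}
X(i,l)\le X(i,j)X(j,l),\qquad i\le j\le l .
\end{equation}
Hence $X(i,j)\le|X|^{j-i}$. By Jacobi's formula for the minors of an inverse, $X^\vee(i,j)=(-1)^{i+j}X^{-1}(i,j)$ also belongs to $\cU$. The map $X\mapsto X^\vee$ reverses products and exchanges $M(\ba)$ and $N(\ba)$. Up to the signs of its entries, the symbol of $X^\vee$ is $X((-1)^pz)^{-1}$.

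We say that $X\in\cU$ is \emph{doubly entire} if $X(z)$ and $X(z)^{-1}$ are entire. For $p\ge2$, a doubly entire $X\ne I$ is \emph{regular} if it cannot be written as $e_i(a)X'$ or $X'e_i(a)$ with $a>0$ and $X'\in\cU$.

\subsection{Results from the literature}

We use the following facts.

\begin{enumerate}
\item[(F1)] \cite{ASW,E1} A non-zero scalar power series with a TN Toeplitz matrix has the form \eqref{eq:edrei} with $\gamma^-=\alpha^-_n=\beta^-_n=0$.

\item[(F2)] \cite{Pi} The following hold for finite matrices. If all minors with consecutive rows and columns are positive, then all minors are positive (Fekete). If a TN matrix has a positive last column, and from each row but the last we subtract the multiple of the next row that cancels its last entry, then the result is TN (Whitney). An invertible TN matrix has an $LDU$ factorization, and the factors are TN.

\item[(F3)] \cite{Lu,LP1,LP2} Let $p\ge2$, and let $w=s_{i_1}\cdots s_{i_\ell}$ be a reduced word in the affine symmetric group. The map $(a_1,\dots,a_\ell)\mapsto e_{i_1}(a_1)\cdots e_{i_\ell}(a_\ell)$ is injective on $(0,\infty)^\ell$, and its image $C_w$ depends only on $w$. Every polynomial $X\in\cU$ with $\det X=1$ lies in some $C_w$. Moreover $C_w\subset\cB w\cB$, where $\cB$ is the group of invertible matrices over $\R[[1/z]]$ with lower triangular constant term, and these double cosets are disjoint. If $\kappa\in\Z^p$ has sum zero, then $\diag(z^{\kappa_1},\dots,z^{\kappa_p})$ is an affine permutation of length $\sum_{i<j}|\kappa_i-\kappa_j|$.

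\item[(F4)] \cite{BJP} If a doubly infinite TN matrix $T$ is bounded and boundedly invertible on $\ell^\infty(\Z)$, then there is $k\in\Z$ such that the sections $T(I,I+k)$, for finite intervals $I$, have uniformly bounded inverses.

\item[(F5)] \cite{RS} Let $C$ be a finite square TN matrix. Place its row indices, in order, on the left side of a rectangle and its column indices on the right side. Call a red and blue coloring of these points \emph{compatible} with a non-crossing perfect matching $\tau$ if arcs between the two sides join equal colors and arcs within one side join different colors. There are numbers $\mathrm{Imm}_\tau(C)\ge0$, the Temperley--Lieb immanants, such that the minor on the red indices times the minor on the blue indices equals $\sum\mathrm{Imm}_\tau(C)$, summed over the compatible $\tau$.
\end{enumerate}

The next lemma is the block version, due to Lam and Pylyavskyy \cite{LP1}, of an argument from \cite{ASW}.

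\begin{lemma}\label{lem:asw}
Suppose that $X\in\cU$ is not a polynomial. Then $X(i,j)>0$ for $i\le j$, the limits $a_i=\lim_{j\to\infty}X(i,j)/X(i+1,j)$ exist, and $X=N(\ba)X'$ with $X'\in\cU$. The radius of convergence of $X(z)$ is $1/(a_1\cdots a_p)$.
\end{lemma}
\begin{proof}
Positivity follows from \eqref{eq:submult} and periodicity. The ratios are non-increasing in $j$, and $X(i,j)/X(i,j-p)\to a_1\cdots a_p$. To see that $(I-A(\ba))X$ is TN, apply Whitney's elimination to a finite submatrix with last column $j$, and let $j\to\infty$.
\end{proof}

\section{The classification}\label{sec:main}

Our first result says that periodic non-intersecting paths account for all TN block Toeplitz matrices.

\begin{theorem}\label{thm:closure}
Let $p,q\ge1$. A $p\times q$ block Toeplitz matrix is TN if and only if it is an entrywise limit of matrices whose symbols are finite convergent products of elementary symbols.
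\end{theorem}

If the determinant of the symbol is not identically zero, the limit can be written down. By Lemma \ref{lem:annulus}, the convergence assumed in the next theorem only excludes matrices of rank one.

\begin{theorem}\label{thm:product}
Let $\phi$ be a $p\times p$ symbol that converges in an annulus, with $\det\phi\not\equiv0$. Then $\phi$ is TN if and only if
\begin{equation}\label{eq:main}
\phi(z)=X_-(1/z)^T\,D\,S(z)^k\,X_+(z),
\end{equation}
where $k\in\Z$, $D$ is a constant positive diagonal matrix, and each of $X_+$ and $X_-$ has the form
\begin{equation}\label{eq:onesided}
\big(N(\ba_1)N(\ba_2)\cdots\big)\;E\;\big(\cdots M(\bb_2)M(\bb_1)\big),\qquad \sum_n(|\ba_n|+|\bb_n|)<\infty .
\end{equation}
Here $E$ is a Poisson step, and all the factors occurring in \eqref{eq:main} converge in the annulus. The elements of $\cU$ are exactly the products \eqref{eq:onesided}.
\end{theorem}

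The rates in \eqref{eq:poisson} are not determined by $E$. One can change time and, for $p\ge3$, use the braid relations between Chevalley generators. For regular symbols we now give parameters that are unique.

Let $p\ge2$. For $1\le k\le p-1$, take a set $\Sigma_k\subset(-1)^k(0,\infty)$ with $\sum_{\lambda\in\Sigma_k}1/|\lambda|<\infty$, and a function $\mu_k:\Sigma_k\to(0,\infty)$. Put $\Delta_0=\Delta_p=1$ and
\begin{equation}\label{eq:Delta}
\Delta_k(z)=\prod_{\lambda\in\Sigma_k}\Big(1-\frac z\lambda\Big).
\end{equation}
Define $\nu_k:\Sigma_k\to(0,\infty)$ by
\begin{equation}\label{eq:munu}
\mu_k(\lambda)\nu_k(\lambda)=\frac{\Delta_{k-1}(\lambda)\Delta_{k+1}(\lambda)}{\lambda^2\Delta_k'(\lambda)^2}.
\end{equation}
Let $\delta_1,\dots,\delta_p$ be the standard basis of $\R^p$. Starting from $L_p=\delta_p$ and $U_p=\delta_p^T$, define column vectors $L_k=(L_{ik})_i$ and row vectors $U_k=(U_{kj})_j$ by
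\begin{equation}\label{eq:LU}
L_k(z)=\delta_k+\sum_{\lambda\in\Sigma_k}\frac{z\,\mu_k(\lambda)}{z-\lambda}L_{k+1}(\lambda),\qquad
U_k(z)=\delta_k^T+\sum_{\lambda\in\Sigma_k}\frac{\lambda\,\nu_k(\lambda)}{\lambda-z}U_{k+1}(\lambda).
\end{equation}
We write $z_k=(-1)^{k-1}z$. All terms in \eqref{eq:LU} are non-negative for $z_k>0$. We call $(\Sigma_k,\mu_k)_{k=1}^{p-1}$ \emph{spectral data} if the series converge there, and then we put
\begin{equation}\label{eq:X}
X(z)=\sum_{k=1}^p\frac{\Delta_k(z)}{\Delta_{k-1}(z)}\,L_k(z)U_k(z).
\end{equation}

\begin{theorem}\label{thm:regular}
Let $p\ge2$.
\begin{enumerate}
\item For any spectral data with all $\Sigma_k$ infinite, \eqref{eq:X} is a Poisson step.
\item Formula \eqref{eq:X} is a bijection between the regular symbols and the spectral data with
\begin{equation}\label{eq:diverge}
\sum_{\lambda\in\Sigma_k}\mu_k(\lambda)=\infty\quad(1\le k\le p-1),\qquad \sum_{\lambda\in\Sigma_1}|\lambda|\,\nu_1(\lambda)\,U_{2p}(\lambda)=\infty .
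\end{equation}
\end{enumerate}
In particular, every regular symbol is a Poisson step.
\end{theorem}

We prove the three theorems in reverse order.

\section{Regular symbols and their spectral data}\label{sec:regular}

Throughout this section $p\ge2$.

\subsection{Three lemmas}

\begin{lemma}\label{lem:poisson}
The Poisson steps are exactly the entrywise limits of finite products of Chevalley generators, and the symbols then converge locally uniformly in $\mathbb C$. They form a closed subsemigroup of $\cU$ and are doubly entire.
\end{lemma}
\begin{proof}
After a change of time we may assume that $|\ba(t)|=|E|$ for all $t$. Then
$$E(i,j)=\int_{0<t_i<\dots<t_{j-1}<1}\prod_{l=i}^{j-1}a_l(t_l)\d t_l\le\frac{|E|^{j-i}}{(j-i)!}.$$
On bounded sets of rates, these iterated integrals are continuous in the weak-$*$ topology of $L^\infty$. Finite products of generators correspond to piecewise constant rates with one non-zero component at a time. Such rates are dense in the weak-$*$ compact set of all rates with a given constant value of $|\ba(t)|$. This proves the first statement, and the second follows since \eqref{eq:poisson} gives $\det E=1$.
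\end{proof}

\begin{lemma}\label{lem:schur}
If $X\in\cU$, then the Schur complement $X'=(X_{rs}-X_{r1}X_{1s}/X_{11})_{r,s=2}^p$, as a function of $-z$, is the symbol of an upper unitriangular TN matrix.
\end{lemma}
\begin{proof}
Let $I,J$ be finite sets of equal size that avoid $1+p\Z$. Let $K$ consist of the elements of $1+p\Z$ in an interval containing $I\cup J$. By triangularity, $X'(I,J)$ is the Schur complement of $X(K,K)$ in $X(I\cup K,J\cup K)$, and $\det X(K,K)=1$. Moving the indices in $K$ to the front gives
$$\det X(I\cup K,J\cup K)=(-1)^{\sum_{i\in I}n(i)+\sum_{j\in J}n(j)}\det X'(I,J),$$
where $n(i)=\lfloor(i-1)/p\rfloor$. This sign is the effect of replacing $z$ by $-z$.
\end{proof}

The third lemma is classical in the theory of Hurwitz matrices, see \cite{D1}.

\begin{lemma}\label{lem:hurwitz}
Let $(F,G)$ be a TN $1\times2$ symbol, where $F$ and $G$ are convergent power series. If $F(0)>0$, then
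\begin{equation}\label{eq:stieltjes}
\frac{G(z)}{F(z)}=\int\frac{\d\sigma(t)}{1+tz}
\end{equation}
for a finite positive measure $\sigma$ with compact support in $[0,\infty)$. Whenever $F,G\not\equiv0$, the function $G/F$ is positive and non-increasing on $(0,\infty)$.
\end{lemma}
\begin{proof}
Write $G/F=\sum_n(-1)^ns_nz^n$. The matrix has an $F$-column followed by a $G$-column for each integer. Restrict the row and column labels to $[-n,n]$ and multiply on the left by the inverse of the triangular Toeplitz matrix of $F$. This preserves the signs of the maximal minors, and turns the $F$-columns into unit vectors. Take $0\le a_1<\dots<a_r\le n$ and $0\le b_1<\dots<b_r\le n$. Consider the maximal minor that uses the $G$-columns $b_1,\dots,b_r$ and all the $F$-columns except $-a_1,\dots,-a_r$. Moving the $G$-column $b_i$ to the vacant place $-a_i$, for $i=1,\dots,r$ in turn, takes $a_i+b_i$ transpositions. The minor therefore equals $\det(s_{a_i+b_j})$. So $(s_n)$ is a Stieltjes moment sequence of at most exponential growth, which proves \eqref{eq:stieltjes}.

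For the last statement, look at the first non-zero term in the sequence of coefficients $F_0,G_0,F_1,G_1,\dots$. If it is $F_k$, apply \eqref{eq:stieltjes} to $z^{-k}(F,G)$. If it is $G_k$, apply \eqref{eq:stieltjes} to $z^{-k}(G,F/z)$, which is the same matrix with shifted columns.
\end{proof}

\subsection{From a symbol to its spectral data}

Let $X\in\cU$ be doubly entire. In this subsection $\Delta_k$ denotes the leading principal $k\times k$ minor of $X(z)$, $\Sigma_k$ is its set of zeros, and $f_k=\Delta_k/\Delta_{k-1}$. We write the Gauss decomposition of $X(z)$ as
$$X=\sum_{k=1}^pf_kL_kU_k,$$
where the $L_k$ are the columns of a lower unitriangular matrix and the $U_k$ are the rows of an upper unitriangular matrix. The entries of $L_k$ and $U_k$ are minors of $X(z)$ divided by $\Delta_k$. The Schur complement $X^{(k)}=\sum_{l\ge k}f_lL_lU_l$ has entries that are minors divided by $\Delta_{k-1}$. By Lemma \ref{lem:schur}, its block with indices $k,\dots,p$ is unitriangular and TN as a function of $z_k$.

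We apply Lemma \ref{lem:hurwitz} to two entries in a row of $X^{(k)}$ and, after a reflection, to two entries in a column. For $i,j>k$ it shows that $U_{kj}$ and $L_{ik}/z_k$ have the form \eqref{eq:stieltjes} in the variable $z_k$. It also shows that, for $i,j\ge k$,
\begin{equation}\label{eq:monotone}
L_{i+1,k}/L_{ik}\ \text{ is non-decreasing and }\ U_{k,j+1}/U_{kj}\ \text{ is non-increasing in }z_k>0,
\end{equation}
provided that the entries involved are not identically zero.

\begin{proposition}\label{prop:form}
The zeros of $\Delta_k$ are simple and lie in $(-1)^k(0,\infty)$. There are positive functions $\mu_k,\nu_k$ satisfying \eqref{eq:munu} such that \eqref{eq:LU} holds after adding terms $z_k\ell_k$ and $u_k$ to the respective right-hand sides, where $\ell_k$ and $u_k$ are constant non-negative vectors.
\end{proposition}
\begin{proof}
The leading $k\times k$ block $Y$ of $X(z)$ is an entire unitriangular TN symbol. By (F1), the entries of the symbol of $Y^\vee$ have only positive poles. Hence the zeros of $\Delta_k=\det Y$ lie in $(-1)^k(0,\infty)$.

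Let $\lambda\in\Sigma_k$ have multiplicity $m$. Then $\Delta_{k\pm1}(\lambda)\ne0$, so $X^{(k)}$, $L_{k+1}$ and $U_{k+1}$ are holomorphic at $\lambda$. Column $k+1$ of $X^{(k)}$ is
\begin{equation}\label{eq:column}
f_k\,U_{k,k+1}\,L_k+f_{k+1}L_{k+1}.
\end{equation}
The second term has a pole of order $m$. The first has a pole of order at most $2-m$, since functions of the form \eqref{eq:stieltjes} have only simple poles. So $m=1$, and the residue of $L_k$ is a non-zero multiple of $L_{k+1}(\lambda)$. We write it as $\lambda\mu_k(\lambda)L_{k+1}(\lambda)$. In the same way, the residue of $U_k$ is $-\lambda\nu_k(\lambda)U_{k+1}(\lambda)$. The vanishing of the residue of \eqref{eq:column} is \eqref{eq:munu}.

Finally, $L_k$ and $U_k$ are meromorphic with poles in $\Sigma_k$. The measures that represent their entries therefore consist of atoms at the points $1/|\lambda|$ and an atom at $0$. The former give the sums in \eqref{eq:LU} and the signs of $\mu_k$ and $\nu_k$. The latter gives $\ell_k$ and $u_k$.
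\end{proof}

\begin{proposition}\label{prop:direct}
A regular symbol is given by \eqref{eq:X}, for spectral data that satisfy \eqref{eq:diverge}.
\end{proposition}
\begin{proof}
\textbf{Step 1.} By (F3), a regular $X$ is not a polynomial. Since it is entire, one of the $a_i$ in Lemma \ref{lem:asw} vanishes, so that $N(\ba)$ is a product of Chevalley generators. Regularity forces $\ba=0$. The same holds after a reflection. The entries of $X(z)$ are transcendental entire functions with non-negative coefficients, and it follows that
\begin{equation}\label{eq:ratios}
\frac{X_{i1}(z)}{X_{i+1,1}(z)}\to0,\qquad \frac{X_{1,i+1}(z)}{X_{1i}(z)}\to0\qquad(z\to+\infty,\ 1\le i\le p),
\end{equation}
where $X_{p+1,1}=zX_{11}$ and $X_{1,p+1}=X_{11}/z$.

\textbf{Step 2.} We show by induction on $k$ that $\ell_k=0$ and $u_k=0$, that $L_{ik}$ and $U_{ki}$ are not identically zero for $i\ge k$, and that
\begin{equation}\label{eq:ratiosk}
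L_{i+1,k}/L_{ik}\to\infty,\qquad U_{k,i+1}/U_{ki}\to0\qquad(z_k\to+\infty,\ k\le i<p).
\end{equation}
For $k=1$ this follows from \eqref{eq:ratios}. Assume it for some $k<p-1$, so that \eqref{eq:LU} holds at level $k$. An entry at level $k+1$ that vanished identically would make the corresponding entry at level $k$ vanish. Likewise, an inequality $L_{i+1,k+1}\le CL_{i,k+1}$ or $U_{k+1,i+1}\ge cU_{k+1,i}$ on $z_{k+1}>0$ would pass to level $k$ and contradict \eqref{eq:ratiosk}. By \eqref{eq:monotone}, this proves \eqref{eq:ratiosk} at level $k+1$.

It follows that $u_{k+1}=0$. Since $L_{p,k+1}=O(z)$, it also follows that only the last component of $\ell_{k+1}$ can be non-zero. If it were positive, then $L_{p,k+1}(\lambda)\ge c|\lambda|$ on $\Sigma_k$, and the convergence of the series for $L_{pk}$ would give $\sum\mu_k(\lambda)<\infty$. But
$$\sum_{\lambda\in\Sigma_k}\mu_k(\lambda)=\lim_{z_k\to+\infty}L_{k+1,k}=\infty .$$
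This completes the induction. The last display, for all $k<p$, is the first condition in \eqref{eq:diverge}. The second condition says that $zU_{1p}(z)\to\infty$, which is part of \eqref{eq:ratios}.

\textbf{Step 3.} It remains to prove \eqref{eq:Delta} and $\Delta_p=1$. By (F1), $f_k$ equals $e^{\gamma_kz_k}$, with $\gamma_k\ge0$, times a ratio of canonical products of genus zero with real zeros. Hence, on each non-real ray,
$$\log|f_{k+1}/f_k|=-(\gamma_k+\gamma_{k+1})\operatorname{Re}z_k+o(|z|).$$
On the other hand,
$$\frac{f_{k+1}}{f_k}=U_{k,k+1}\Big(\frac1s-L_{k+1,k}\Big),\qquad s=\frac{X^{(k)}_{k,k+1}}{X^{(k)}_{k+1,k+1}} .$$
By Lemma \ref{lem:hurwitz}, $s$ is a non-zero function of the form \eqref{eq:stieltjes} in $z_k$. So $f_{k+1}/f_k=O(z)$ on non-real rays. A ray with $\operatorname{Re}z_k<0$ gives $\gamma_k=\gamma_{k+1}=0$. Thus $\Delta_k=f_1\cdots f_k$ is the canonical product over its zeros, for all $k\le p$.
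\end{proof}

\subsection{From spectral data to a symbol}

We start with finite data. The sizes of the sets $\Sigma_k$ cannot be arbitrary, and we take them strictly concave in $k$.

\begin{proposition}\label{prop:finite}
Let $n\ge1$ and $d_k=nk(p-k)$. For all spectral data with $\#\Sigma_k=d_k$, the symbol \eqref{eq:X} is a finite product of Chevalley generators.
\end{proposition}
\begin{proof}
Put $\kappa_k=d_k-d_{k-1}$. This sequence is strictly decreasing, so $w=\diag(z^{\kappa_1},\dots,z^{\kappa_p})$ has length $\ell=\sum_{i<j}(\kappa_i-\kappa_j)=2\sum_kd_k$. The data in question form a connected manifold $\mathcal D$ of the same dimension $\ell$.

Take a point of $\mathcal D$. By \eqref{eq:munu}, the poles of the terms $k$ and $k+1$ of \eqref{eq:X} cancel at each $\lambda\in\Sigma_k$. So $X$ is a polynomial with $\det X=1$, and $X(0)$ is upper unitriangular. The matrix with columns $L_k$ and the matrix with rows $U_k$ both belong to $\cB$, and $\Delta_k/\Delta_{k-1}$ has degree $\kappa_k$. Hence $X\in\cB w\cB$. By (F3), $X\in C_w$ if and only if $X$ is TN. The set $\mathcal D_+\subset\mathcal D$ where this happens is therefore closed.

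Conversely, take $X\in C_w$ and write $X=g_1wg_2$ with $g_1,g_2\in\cB$. With $K=\{1,\dots,k\}$, the Cauchy--Binet formula gives, for the $k\times k$ minors of the symbol,
$$\det X_{I,J}(z)=z^{d_k}\big(\det g_1(\infty)_{I,K}\,\det g_2(\infty)_{K,J}+O(1/z)\big).$$
Since $g_1(\infty)$ and $g_2(\infty)$ are lower triangular, $\Delta_k$ has degree $d_k$, $L_k$ is bounded at infinity, and $U_k(\infty)=\delta_k^T$. By Proposition \ref{prop:form}, $X$ is given by \eqref{eq:X} for a point of $\mathcal D$. We obtain a continuous injective map $(0,\infty)^\ell\to\mathcal D$ with image $\mathcal D_+$. By invariance of domain, $\mathcal D_+$ is open. Hence $\mathcal D_+=\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Suppose that all $\Sigma_k$ are infinite. Keep only the $nk(p-k)$ points of $\Sigma_k$ closest to the origin, with the same values of $\mu_k$, and mark the resulting objects by a superscript $n$. With $R_k=\Delta_k/\Delta_k^n$, equation \eqref{eq:munu} gives
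$$\nu_k^n(\lambda)=\nu_k(\lambda)\,\frac{R_k(\lambda)^2}{R_{k-1}(\lambda)R_{k+1}(\lambda)},\qquad\lambda\in\Sigma_k^n .$$
Here $0<R_k(\lambda)\le1$. Also $R_{k\pm1}(\lambda)\ge1$, because $\Sigma_{k\pm1}$ lies on the opposite half-line. So $\nu_k^n\le\nu_k$ and $\nu_k^n\to\nu_k$. By dominated convergence and downward induction on $k$, we have $L_k^n\to L_k$ and $U_k^n\to U_k$ locally uniformly off $\Sigma_k$. Hence $X^n\to X$ near $z=0$, and so entrywise. Proposition \ref{prop:finite} and Lemma \ref{lem:poisson} prove part 1.

Formula \eqref{eq:X} is the Gauss decomposition of $X$, so $X$ determines the data. In view of Proposition \ref{prop:direct}, it remains to show that \eqref{eq:diverge} implies that $X$ is regular.

The first condition in \eqref{eq:diverge} gives $L_{ik}\to\infty$ as $z_k\to+\infty$ for all $i>k$. The second gives $z_1U_{1p}\to\infty$. If $z_{k+1}U_{k+1,p}$ were bounded, then so would be $z_kU_{kp}$, since $\sum\nu_k(\lambda)<\infty$. Thus $z_kU_{kp}\to\infty$ for all $k$, and \eqref{eq:monotone} gives $z_kU_{kj}\to\infty$ for all $j\ge k$. Any finite number of terms of the sums in \eqref{eq:LU} is therefore negligible as $z_k\to+\infty$, and \eqref{eq:ratiosk} follows by downward induction on $k$. Together with $L_{p1}=o(z)$ and $zU_{1p}\to\infty$, this proves \eqref{eq:ratios}. But $X=e_i(a)X'$ implies $X_{i1}\ge aX_{i+1,1}$ for $z>0$, and $X=X'e_i(a)$ implies $X_{1,i+1}\ge aX_{1i}$. So $X$ is regular.
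\end{proof}

\section{Factorization of non-singular symbols}\label{sec:fact}

In this section we prove Theorem \ref{thm:product}. The products in its statement are TN since their factors are, so only the converse needs proof.

\subsection{Triangular symbols}

Let $X\in\cU$. The first reduction follows \cite{LP1}. Apply Lemma \ref{lem:asw} repeatedly, taking $\ba=0$ for a polynomial. This gives $X=N(\ba_1)\cdots N(\ba_n)X_n$ with $\sum|\ba_n|\le|X|$. Since $\ba_n\to0$, the radius of convergence of $X_n$ tends to infinity. The $X_n$ decrease entrywise, so their limit $X_\infty\in\cU$ is entire. Now apply the same argument to $X_\infty^\vee$. We obtain \eqref{eq:onesided} with a factor $E\in\cU$ such that $E^\vee$ is entire. Since $E\le X_\infty$ entrywise, $E$ is doubly entire.

If $p=1$, then $E=e^{\gamma z}$ by (F1). Let $p\ge2$, and consider all factorizations $E=E'YE''$ with $Y\in\cU$ and Poisson steps $E',E''$. By Lemma \ref{lem:poisson} they form a compact set for entrywise convergence. Choose one for which $|Y|$ is minimal. Then $Y$ is doubly entire, and it is either $I$ or regular. By Theorem \ref{thm:regular} it is a Poisson step, and hence so is $E$.

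\subsection{Two-sided symbols}

Let $T$ be the matrix of $\phi$. After a rescaling, the unit circle lies in the annulus and $\det\phi$ has no zero on it. Then $T$ is boundedly invertible on $\ell^\infty(\Z)$. Conjugation by $S$ preserves $\cU$, so we may multiply $T$ by a power of $S$. By (F4) we may thus assume that the sections $T(I,I)$ have inverses bounded by a constant $C$.

For $a\le i\le r,s$ and $K=\{a,\dots,i-1\}$, put
$$\theta^a_i(r,s)=\frac{\det T(K\cup\{r\},K\cup\{s\})}{\det T(K,K)} .$$
By (F2), the restriction of $T$ to the indices $\ge a$ is a product $P^aD^aQ^a$ of a lower unitriangular, a diagonal and an upper unitriangular TN matrix. Their entries are given by
$$D^a(i,i)=\theta_i^a(i,i),\qquad P^a(r,i)=\frac{\theta_i^a(r,i)}{\theta_i^a(i,i)},\qquad Q^a(i,s)=\frac{\theta_i^a(i,s)}{\theta_i^a(i,i)} .$$
The number $1/\theta_i^a(i,i)$ is an entry of the inverse of a section, so it is at most $C$. The Desnanot--Jacobi identity gives $0\le\theta_i^{a-1}\le\theta_i^a\le T$. Hence the three factors converge as $a\to-\infty$, and their limits are block Toeplitz and TN. The triangular ones are entrywise at most $CT$, so they converge in the annulus. By dominated convergence, the product of the limits is $T$. This proves \eqref{eq:main} with $X_\pm\in\cU$. The geometric steps in $X_\pm$ are dominated by $X_\pm$, so they also converge in the annulus. This completes the proof of Theorem \ref{thm:product}. \qed

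\begin{remark}\label{rem:wiener}
Let $\cG$ be the closure of the finite products of elementary symbols that converge on the unit circle, in the norm given by the sum of the absolute values of all Laurent coefficients. It is closed under products and transposition. Poisson steps belong to $\cG$, by Lemma \ref{lem:poisson} or, for $p=1$, since $(1+\gamma z/n)^n\to e^{\gamma z}$. Hence every TN square symbol that is analytic and invertible on the unit circle belongs to $\cG$.
\end{remark}

\section{Singular and rectangular symbols}\label{sec:singular}

We now prove Theorem \ref{thm:closure} by reducing the size of the blocks. We call a TN $p\times q$ block Toeplitz matrix \emph{stochastic} if its rows have sum one. All its minors are then at most one. We will consider matrices with
\begin{equation}\label{eq:decay}
T(i,j)\le C\rho^{|i/p-j/q|},
\end{equation}
for a fixed $\rho<1$. Row $i$ of $T$ is denoted by $T_i$.

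\subsection{Two estimates}

\begin{lemma}\label{lem:compact}
Suppose that $T=YT'$ satisfies \eqref{eq:decay}, where $Y$ and $T'$ are stochastic with blocks of size $p\times p$ and $p\times q$. Then, for some $k\in\Z$, the matrices $YS^{pk}$ and $S^{-pk}T'$ satisfy \eqref{eq:decay}, for their respective block sizes, with a constant that depends only on $C,\rho,p,q$.
\end{lemma}
\begin{proof}
Some entry of $T_0$ is at least a constant $c>0$. The column sums of $T'$ are at most $p$, so $Y(0,j)\ge c/p$ for some $j$. After a shift, $0\le j<p$. Then $T'_j\le(p/c)T_0$. By the $2\times2$ minors, the rows of $T'$ are stochastically increasing. The rows $0,\dots,p-1$ thus lie between $T'_{j-p}$ and $T'_{j+p}$, which gives the bound for $T'$. Consequently, for every $j$ there is an $l$ with $|j/p-l/q|$ bounded and $T'(j,l)\ge c'$. Now use $Y(i,j)\le T(i,l)/c'$.
\end{proof}

The next inequality concerns partial sums of Laplace expansions. Related inequalities go back to Gantmacher and Krein, see \cite{FV}. For $m$ row vectors and a set $J'$ of $m$ columns, we write $\det_{J'}$ for the corresponding minor.

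\begin{lemma}\label{lem:laplace}
Let $T$ be stochastic, let $I=\{1,\dots,n\}$, and let $J$ be a set of $n-1$ columns. Put $w_k=\det T(I\setminus\{k\},J)$ for $k\in I$, and $w_k=0$ otherwise. Let
$$y=\sum_k(-1)^kw_kT_k,\qquad V_i=\sum_{k\le i}(-1)^{i-k}w_kT_k .$$
Then, for all $i\in\Z$, all $m\ge1$ and all sets $J'$ of $m$ columns,
\begin{equation}\label{eq:laplace}
{\det}_{J'}(V_i,T_{i+1},\dots,T_{i+m-1})\ge-\sum_{j\in J'}|y(j)| .
\end{equation}
\end{lemma}
\begin{proof}
If $i\le0$, then $V_i=0$. If $i+m-1\ge n$, we may replace $V_i$ by $\pm y$ and expand along the first row. In the remaining case $R=\{i+1,\dots,i+m-1\}\subset I$, and the left-hand side of \eqref{eq:laplace} is
$$\sum_{k=1}^i(-1)^{i-k}\pi_k,\qquad \pi_k=\det T(I\setminus\{k\},J)\,\det T(\{k\}\cup R,J').$$

We apply (F5) to the square TN matrix with rows $I$ and $R$ and columns $J$ and $J'$, listed in order with repetitions. Then $\pi_k$ is a product of complementary minors, and we color the indices of its second factor red. A matching that does not join the two copies of a repeated index is compatible with a coloring in which both copies have the same color. The corresponding product of minors vanishes, and hence so does the immanant. We may therefore ignore all repeated indices. This leaves the rows $I\setminus R$, of which only $k$ is red, and the columns in the symmetric difference of $J$ and $J'$.

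In a compatible matching, an arc between two rows must contain $k$. There are thus two cases. In the first, $k$ is joined to its predecessor or its successor in $I\setminus R$, and the matching stays compatible if the colors of these two rows are exchanged. In the second, $k$ is joined to a column $j\in J'\setminus J$. Hence
$$\pi_k=t_{k-1}+t_k+r_k .$$
Here $t_k\ge0$ is the contribution of the matchings that join $k$ to its successor, $t_0=0$, and $r_k\ge0$ is the contribution of the second case.

In the second case, color the arc from $k$ to $j$ blue. This shows that the matching occurs in the expansion of
$$\det T(I,J\cup\{j\})\,\det T(R,J'\setminus\{j\})\le|y(j)| .$$
Since the matching and $j$ determine $k$, we get $\sum_kr_k\le\sum_{j\in J'}|y(j)|$. The alternating sum of the $\pi_k$ is at least $t_i-\sum_k r_k$, and the lemma follows.
\end{proof}

\subsection{Splitting off a Bernoulli step}

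\begin{proposition}\label{prop:split}
Let $T$ be stochastic and satisfy \eqref{eq:decay}. Suppose that its symbol has rank less than $p$ at some point of the unit circle. Then $T=BT'$, where $T'$ is stochastic and $B$ is bidiagonal with $p$-periodic entries
$$B(i,i-1)=\alpha_i\in[0,1],\qquad B(i,i)=1-\alpha_i,\qquad \prod_{i=1}^p\alpha_i=\prod_{i=1}^p(1-\alpha_i).$$
\end{proposition}
\begin{proof}
\textbf{Step 1.} All minors of the stochastic Toeplitz matrix $G_\varepsilon=\exp(\varepsilon(S+S^{-1}-2I))$ are positive, by the Karlin--McGregor formula \cite{KM}. The matrix $T$ has infinite rank, because widely spaced translates of a non-zero entry form the diagonal of a diagonally dominant submatrix. By the Cauchy--Binet formula, all minors of $G_\varepsilon TG_\varepsilon$ are positive. This matrix satisfies the hypotheses uniformly in $\varepsilon\le1$, and by Lemma \ref{lem:compact} the conclusion survives the limit $\varepsilon\to0$. So we may assume that all minors of $T$ are positive.

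\textbf{Step 2.} We construct approximate null vectors by an extremal argument in the spirit of \cite{BFP}. By hypothesis, $T$ has a non-zero complex left null vector with periodic modulus. Truncate it to $I=\{1,\dots,n\}$ and take the real or the imaginary part. This gives $v\in\R^I$ with $\|v\|_1\ge cn$ and $\|vT\|_1=O(1)$ as $n\to\infty$.

Choose a finite set $\mathcal J$ of at least $n$ columns that carries all but $1/n$ of the mass of each row in $I$. Maximize $\|v\|_1$ over the polytope $\{v\in\R^I:\sum_{j\in\mathcal J}|(vT)(j)|\le1\}$. The maximum is at least $c'n$ and is attained at a vertex. At a vertex, $vT$ vanishes on a set $J$ of $n-1$ columns, so $v$ is proportional to the vector $((-1)^kw_k)$ of Lemma \ref{lem:laplace}. Inequality \eqref{eq:laplace} is homogeneous in $w$, and we normalize by $\sum_k w_k=1$. Then $\|y\|_1=O(1/n)$.

\textbf{Step 3.} The identity $V_{i-1}+V_i=w_iT_i$ and the left-hand side of \eqref{eq:laplace} are linear in $(w,V)$. We sum them over all translates, replacing $w_i$ by $\sum_lw_{i+pl}$ and $V_i(j)$ by $\sum_lV_{i+pl}(j+ql)$. The right-hand sides of \eqref{eq:laplace} add up to at least $-m\|y\|_1=O(m/n)$. The case $m=1$, together with the identity, shows that the entries of the new $V$ are bounded uniformly in $n$. Let $n\to\infty$ along a subsequence. We obtain a periodic sequence $w\ge0$ with $w_1+\dots+w_p=1$, and a $p\times q$ block Toeplitz matrix $V$, such that
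\begin{equation}\label{eq:cone}
V_{i-1}+V_i=w_iT_i,\qquad {\det}_{J'}(V_i,T_{i+1},\dots,T_{i+m-1})\ge0
\end{equation}
for all $i$, $m$ and $J'$.

\textbf{Step 4.} We claim that $V$ is TN. Fix a finite window of rows and columns. On this window, \eqref{eq:cone} has a solution with all $w_i>0$ and all inequalities strict: start from $V=0$ in the row preceding the window, and let $w_i$ increase so fast that $V_i/w_i$ is close to $T_i$. Add a small multiple of this solution to $(w,V)$. For the sum, row operations give
$${\det}_{J'}(V_i,\dots,V_{i+m-1})=w_{i+1}\cdots w_{i+m-1}\,{\det}_{J'}(V_i,T_{i+1},\dots,T_{i+m-1})>0 .$$
By Fekete's criterion, all minors of the sum in the window are positive. Letting the multiple tend to zero proves the claim.

No row of $V$ vanishes. Indeed, $V_i=0$ would imply $V_{i+p}=0$, and then \eqref{eq:cone} would give a non-trivial linear relation between $T_{i+1},\dots,T_{i+p}$. Let $s_i>0$ be the sum of $V_i$, so that $w_i=s_{i-1}+s_i$. The proposition holds with $T'_i=V_i/s_i$ and $\alpha_i=s_{i-1}/w_i$.
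\end{proof}

\subsection{Proof of Theorem \ref{thm:closure}}

Limits of TN matrices are TN, so we only have to prove the converse. A TN matrix of rank at most one has, after a rescaling, the entries $u_iv_j$ with $u,v\ge0$ periodic. It is the limit as $a\uparrow1$ of the matrix with symbol $u\,\frac{1-a^2}{(1-az)(1-a/z)}\,v^T$, and this is a product of elementary symbols.

By Lemma \ref{lem:annulus} and a rescaling, it remains to show that every TN matrix $T$ whose symbol is analytic near the unit circle belongs to the set $\cG$ of Remark \ref{rem:wiener}. We use induction on $p+q$. By transposing, we may assume that $p\ge q$. A class of zero rows can be deleted, so after multiplication by a diagonal matrix we may also assume that $T$ is stochastic.

Consider all factorizations $T=YT'$, with $Y$ and $T'$ as in Lemma \ref{lem:compact} and $Y\in\cG$. The choice $Y=I$ is one of them. Denote the columns of $Y$ by $Y^j\in\ell^2(\Z)$, and put
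$$H(Y)=\sum_{j=1}^p\|Y^j\|_2 .$$
By Lemma \ref{lem:compact}, there is a factorization that minimizes $H(Y)$. If the symbol of $T'$ has rank $p$ on the whole unit circle, then $p=q$, and $T'\in\cG$ by Remark \ref{rem:wiener}. Then $T\in\cG$.

Otherwise, Proposition \ref{prop:split} gives $T=(YB)T''$ with $YB\in\cG$. The columns of $YB$ are
$$(1-\alpha_j)Y^j+\alpha_{j+1}Y^{j+1}.$$
For at least one $j$ both coefficients are positive, since otherwise the $\alpha_j$ would be all zero or all one. The triangle inequality gives $H(YB)\le H(Y)$, and equality must hold by minimality. So $Y^j$ and $Y^{j+1}$ are linearly dependent for this $j$. This cannot happen for $p=1$, where they are non-zero translates of each other.

One of the two columns is therefore a non-negative multiple of the other. Delete its residue class from $Y$ to obtain $Y^\flat\in\cG$, with blocks of size $p\times(p-1)$. Then $Y=Y^\flat W$, where $W$ is a Chevalley generator, or the transpose of one, with a class of rows deleted. The matrix $WT'$ is TN with blocks of size $(p-1)\times q$, so it belongs to $\cG$ by the induction hypothesis. Hence $T=Y^\flat\,(WT')\in\cG$. \qed

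\section{Examples}\label{sec:examples}

\subsection{Non-intersecting paths}

Up to the weights of the holding times, the minors of a Poisson step are the transition probabilities of independent particles on $\Z$ that are killed when two of them meet \cite{KM}. The particles jump from $i$ to $i+1$ at the rate $a_i(t)$. Theorem \ref{thm:product} therefore identifies all the processes of \cite{BD} with non-singular TN symbols. Each of them is a marginal of an ensemble of non-intersecting paths with periodic Bernoulli, geometric and Poisson steps.

For $p\ge2$, the determinant of a Poisson step is one. So the determinant of a TN symbol has no exponential factor, in contrast to \eqref{eq:edrei}.

\subsection{Strings}

For $p=2$, equation \eqref{eq:poisson} is the equation of a Krein string with length element $a_1\d t$ and mass element $a_2\d t$. In Theorem \ref{thm:regular} there is a single measure $\mu$, and the series \eqref{eq:LU} converge if and only if
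$$\sum_\lambda\frac{\mu(\lambda)}{|\lambda|}<\infty,\qquad \sum_\lambda\frac1{\mu(\lambda)\,\lambda^2\,\Delta_1'(\lambda)^2}<\infty .$$
We recover the existence part of the inverse spectral theory of strings with finite length and mass \cite{KK}. For general $p$, Theorem \ref{thm:regular} is an existence theorem for strings of order $p$. We make no claim about the uniqueness of the rates.

\subsection{An isospectral family}

Let $p\ge2$. The symbol $\exp(tS(z))$, $t>0$, has the matrix entries $t^{j-i}/(j-i)!$. It is regular, since $X(i,j)/X(i+1,j)$ and $X(i,j+1)/X(i,j)$ tend to zero as $j-i\to\infty$. Multiply its weights $\mu_k(\lambda)$ by arbitrary numbers in $[1/2,2]$. This affects neither the convergence in \eqref{eq:LU} nor the divergence in \eqref{eq:diverge}. We obtain an infinite-dimensional family of distinct regular symbols, all with the same leading principal minors. For $p=1$ the corresponding family consists of $e^{tz}$ alone.

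\end{document}
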